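\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Ci}{\mathbb{S}^1}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ha}{\mathcal{H}}

\title{Quasisymmetric embeddings of trees and planar continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question of Bonk and Meyer by showing that every \emph{quasiconformal tree} admits a quasisymmetric embedding into the plane. Moreover, the image can be chosen quasiconvex, with a John domain as its complement. We also characterize the continua of bounded turning which embed quasisymmetrically into $\Sp$, and those which are equivalent to porous subsets of $\Sp$. The main condition is an upper Ahlfors $2$-regularity bound in which each hole is counted with the square of its diameter.
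\end{abstract}

\maketitle

\section{Introduction}

A theorem of Tukia and V\"ais\"al\"a \cite{TV} says that a metric arc is quasisymmetrically equivalent to a segment if and only if it is doubling and of bounded turning. A \emph{tree} is a locally connected metric continuum which contains no Jordan curve, and a \emph{quasiconformal tree} is a tree which is doubling and of bounded turning. Bonk and Meyer \cite{BM20} proved that every quasiconformal tree is quasisymmetrically equivalent to a geodesic tree. They asked whether it can always be embedded quasisymmetrically into the plane, and whether the image can be taken to be quasiconvex, with a John domain as its complement.

Planar embeddings were found for uniformly branching trees by Bonk and Meyer \cite{BM22}, and for trees with uniformly separated branch points by Chrontsios-Garitsis, Ioannidis and Vellis \cite{CIV}. To our knowledge, the latter is the best previous result. For general quasiconformal trees, David, Eriksson-Bique and Vellis \cite{DEV} obtained bi-Lipschitz embeddings into Euclidean spaces whose dimension depends on the tree. We answer the question with no assumption on the branching.

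\begin{theorem}\label{tree}
Every quasiconformal tree $T$ admits an $\eta$-quasisymmetric embedding $f\colon T\to\C$ such that $f(T)$ is $C$-quasiconvex and its complement is a $C$-John domain. Here $\eta$ and $C$ depend only on the doubling and bounded turning constants of $T$.
\end{theorem}

The terminology is explained in Section \ref{prelim}. The embedding comes from a result on general continua. A \emph{planar continuum} is a continuum $X\subset\Sp$ with a metric $d$ which induces its topology. No other relation between $d$ and the spherical metric is assumed, and balls and diameters in $X$ refer to $d$. The components $U$ of $\Sp\setminus X$ are the \emph{faces} of $X$. We call $X$ \emph{admissible} if there are $L\geq1$ and $1\leq Q<2$ such that the following hold.
\begin{enumerate}
\item[(A1)] $X$ is $L$-doubling and of $L$-bounded turning.
\item[(A2)] For every Jordan curve $J\subset X$, one of the components $V$ of $\Sp\setminus J$ satisfies $\diam(X\cap\overline V)\leq L\diam(J)$.
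\item[(A3)] For all $x\in X$ and $r>0$,
\[
\Ha^2(B(x,r))+\sum_{U:\ \partial U\subset B(x,r)}\diam(\partial U)^2\leq Lr^2 .
\]
\item[(A4)] The boundary of every face is $(L,Q)$-homogeneous.
\end{enumerate}

\begin{theorem}\label{main}
If $X$ is an admissible planar continuum, then there is a homeomorphism $F\colon\Sp\to\Sp$ whose restriction to $(X,d)$ is $\eta$-quasisymmetric, where $\eta$ depends only on $L$ and $Q$. Conversely, a continuum of bounded turning in the standard $\Sp$ is admissible for the spherical metric.
\end{theorem}

Thus a continuum of bounded turning embeds quasisymmetrically into $\Sp$ exactly when it is quasisymmetrically equivalent to an admissible one.

Condition (A3) resembles an estimate in the proof of the cofat uniformization theorem of Li and Rajala \cite{LR}, which builds on Schramm's transboundary modulus \cite{Sch}. There each hole is given its diameter as a weight, so that the left side of (A3) is the mass of a ball. For fat holes in an upper Ahlfors $2$-regular sphere, area bounds both the number of large holes and the squared diameters of the small ones. Here we fill the faces with fat disks, and the mass in (A3) becomes the area of an upper Ahlfors $2$-regular sphere.

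The obstacle is that faces may touch each other and themselves, and that at the outset there is no area with which to count them. A tree has a single face, which meets itself along every arc. We therefore count pieces of face boundaries, and replace area by the non-planarity of $K_{3,3}$; see Proposition \ref{packing}.

Let us place these results among the earlier ones. The case $X=\Sp$ of Theorem \ref{main} is the theorem of Bonk and Kleiner \cite{BK}, on which our proof relies. Filling holes with disks in order to apply that theorem is an idea of Merenkov and Wildrick \cite{MW}, who used an $\ell^2$-condition like (A3), and of Ha\"issinsky \cite{Hai}, who treated carpets of conformal dimension less than two. Cheeger and Eriksson-Bique \cite{CE} embedded planar Loewner carpets. In these embedding theorems the holes are bounded by uniformly relatively separated quasicircles. See also \cite{HL,HR} for approaches through transboundary modulus, and \cite{Nta} for a survey.

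Lin and Rohde \cite{LinR} studied the conformal welding of trees with John complements. To obtain quasiconvexity in Theorem \ref{tree}, we enlarge the tree and weld it so that each of its branches is fixed along a central arc by an anticonformal reflection. A similar use of reflections is familiar from finite conformally balanced trees \cite{Bis}.

Below dimension two, Conditions (A3) and (A4) hold automatically. This leads to a characterization by quasisymmetric invariants.

\begin{theorem}\label{porous}
A metric continuum $X$ of bounded turning is quasisymmetrically equivalent to a porous subset of\, $\Sp$ if and only if its conformal Assouad dimension is less than $2$ and it has a topological embedding into $\Sp$ for which {\rm(A2)} holds.
\end{theorem}

Condition (A2) is void for trees, and it holds for every embedding of a linearly locally connected continuum.

\section{Preliminaries}\label{prelim}

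Continua are assumed to have more than one point. We write $B(x,r)$ for open balls, $S(x,r)$ for metric spheres, and $[x,y]$ for the arc joining two points of a tree. Hausdorff measure $\Ha^2$ is normalized to agree with area in $\C$.

\subsection{Metric notions}
A metric space is \emph{$L$-doubling} if each ball can be covered by $L$ balls of half the radius. It is \emph{$(L,Q)$-homogeneous} if every set whose mutual distances lie in $[r,R]$, $0<r\leq R$, has at most $L(R/r)^Q$ points. The infimum of the possible $Q$ is the \emph{Assouad dimension}.

A space is of \emph{$L$-bounded turning} if any two points $x,y$ lie in a continuum of diameter at most $Ld(x,y)$. It is \emph{$L$-quasiconvex} if they can be joined by a path of length at most $Ld(x,y)$. A domain $G$ is \emph{$L$-John} if any two of its points are joined by an arc in $G$, each point $z$ of which cuts off a subarc of diameter at most $L\dist(z,\partial G)$. A subset of a compact space $Z$ is \emph{porous} if, for some $c>0$, every ball of radius $r\leq\diam(Z)$ contains a ball of radius $cr$ which misses the subset.

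If $(X,d)$ is a continuum of $L$-bounded turning, then
\begin{equation}\label{normal}
d^*(x,y):=\inf\{\diam(E): E\subset X \text{ is a continuum containing } x,y\}
\end{equation}
is a metric with $d\leq d^*\leq Ld$ whose open balls are connected. Hence $X$ is locally connected, and these balls are arcwise connected. On a tree, $d^*(x,y)$ is the $d^*$-diameter of $[x,y]$.

\subsection{Quasisymmetric maps}
An embedding $f$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if $d(x,y)\leq t\,d(x,z)$ implies $d(f(x),f(y))\leq\eta(t)\,d(f(x),f(z))$. For non-degenerate bounded sets $A\subset B$ we then have
\begin{equation}\label{qsdiam}
\frac{1}{2\eta\big(\frac{\diam B}{\diam A}\big)}\leq\frac{\diam f(A)}{\diam f(B)}\leq\eta\Big(\frac{2\diam A}{\diam B}\Big).
\end{equation}
On a connected space one can take $\eta(t)=C\max\{t^a,t^{1/a}\}$ with $0<a\leq1$. For an embedding of $\Ci$ into $\C$ it suffices to check the definition with $t=1$. See \cite[Chapters 10 and 11]{Hei} for these facts.

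Quasisymmetric maps preserve doubling, bounded turning and (A2). Quasisymmetric homeomorphisms between continua also preserve porosity of subsets; cf.\ \cite{Vai}. A porous subset of $\Sp$ is $(L,Q)$-homogeneous, with $L$ and $Q<2$ depending only on the porosity constant \cite[Theorem 5.2]{Luu}. The \emph{conformal Assouad dimension} of $X$ is the infimum of the Assouad dimensions of its quasisymmetric images.

A compact space $Z$ is \emph{Ahlfors $2$-regular} if $\Ha^2(B(z,r))$ is comparable to $r^2$ for $0<r\leq\diam(Z)$. It is \emph{linearly locally connected} (LLC) if there is a $\lambda\geq 1$ with the following properties: any two points of $B(z,r)$ lie in a continuum in $B(z,\lambda r)$, and any two points outside $B(z,\lambda r)$ lie in a continuum outside $B(z,r)$.

\begin{theorem}[Bonk--Kleiner \cite{BK}]\label{BKthm}
An Ahlfors $2$-regular LLC space homeomorphic to $\Sp$ admits an $\eta$-quasisymmetric map onto $\Sp$, where $\eta$ depends only on the regularity and LLC constants.
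\end{theorem}

\begin{theorem}[Herron--Meyer \cite{HM}]\label{HMthm}
A metric Jordan curve which is of $L$-bounded turning and $(L,Q)$-homogeneous, $Q<2$, admits a bi-Lipschitz embedding into $\C$ with constant depending only on $L$ and $Q$.
\end{theorem}

\begin{theorem}[Kinneberg {\cite[Proposition 2.4]{Kin}}, see also \cite{Car}]\label{Kthm}
Every quasiconformal tree has conformal Assouad dimension $1$.
\end{theorem}

\subsection{John domains}
The first claim below is due to N\"akki and V\"ais\"al\"a \cite[Theorem 4.5]{NV}. The second is Jones's removability theorem; see \cite{JS}.

\begin{theorem}\label{john}
Let $K\subset\C$ be a tree of $L$-bounded turning. Then its complement is a $C(L)$-John domain. Moreover, $K$ has zero area, and if $u$ is continuous in an open set $V$ and $u\in W^{1,2}(V\setminus K)$, then $u\in W^{1,2}_{\rm loc}(V)$.
\end{theorem}

We also use the Gehring--Hayman theorem \cite[Theorem 4.20]{Pom}: in a simply connected domain $V\subsetneq\C$, a hyperbolic geodesic segment is at most an absolute constant times as long as any path in $V$ with the same endpoints.

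\section{Estimates for boundary walks}\label{walks}

Throughout this section, $X$ is a planar continuum satisfying (A1). By \eqref{normal} we may assume that its balls are connected; this only changes the constant $L$ in (A1)--(A4). Until the end of Section \ref{porousproof}, $C$ and $c$ denote positive constants which depend only on the constants in the hypotheses.

Each face $U$ is simply connected, and its boundary is locally connected. Hence a Riemann map extends to a continuous surjection
\[
\varphi_U\colon\overline\D\to\overline U .
\]
It maps $\Ci$ onto $\partial U$ and is not constant on any arc; see \cite[Chapter 2]{Pom}.

A \emph{walk} is a pair $(U,I)$, where $U$ is a face and $I\subsetneq\Ci$ is a closed arc. Its \emph{trace} is $\varphi_U(I)\subset X$, and its \emph{size} is the diameter of the trace. Two walks are \emph{non-overlapping} if their faces differ or their arcs have disjoint interiors. Their traces may still coincide. Everything that follows rests on the next estimate, which is proved in Section \ref{packingproof}.

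\begin{proposition}\label{packing}
There is an $N=N(L)$ such that, for all $x\in X$ and $r>0$, a family of pairwise non-overlapping walks of size at least $r$ whose traces meet $B(x,r)$ has at most $N$ members.
\end{proposition}

Any three points of $\partial U$ lie on the trace of one walk. Therefore
\begin{equation}\label{large}
\#\{U:\ \diam(\partial U)\geq r,\ \partial U\cap B(x,r)\neq\emptyset\}\leq N .
\end{equation}

\begin{lemma}\label{disk}
Suppose that {\rm(A4)} also holds. For each face $U$ there are a closed Jordan region $Y_U\subset\C$ and a homeomorphism $\theta_U\colon Y_U\to\overline\D$ such that $\psi_U:=\varphi_U\circ\theta_U$ has the following properties.
\begin{enumerate}
\item[(i)] $d(\psi_U(s),\psi_U(t))\leq|s-t|$ for all $s,t\in\partial Y_U$.
\item[(ii)] $\diam(I)\leq C\diam(\psi_U(I))$ for every arc $I\subset\partial Y_U$. In particular, $\diam(Y_U)\leq C\diam(\partial U)$.
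\item[(iii)] Any $s,t\in\partial Y_U$ are joined by an arc of $\partial Y_U$ of diameter at most $C|s-t|$.
\item[(iv)] For all $x\in X$ and $r>0$, the set $\partial Y_U\cap\psi_U^{-1}(B(x,r))$ can be covered by $N$ disks of radius $Cr$.
\end{enumerate}
\end{lemma}

\begin{proof}
For distinct $s,t\in\Ci$, let $\delta(s,t)$ be the smaller of the sizes of the two walks in $U$ with endpoints $s,t$. This defines a metric which induces the usual topology of $\Ci$, and $\delta(s,t)\geq d(\varphi_U(s),\varphi_U(t))$. The $\delta$-diameter of an arc equals its size. In particular, $(\Ci,\delta)$ is of $1$-bounded turning.

Consider $n\geq2$ points whose mutual $\delta$-distances lie in $[r,R]$. They divide $\Ci$ into $n$ non-overlapping walks of size at least $r$. The images of the points form a subset of $\partial U$ of diameter at most $R$, which by (A4) is covered by $L(R/r)^Q$ balls of radius $r$. Proposition \ref{packing} gives $n\leq NL(R/r)^Q$.

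By Theorem \ref{HMthm} and a scaling, there are a closed Jordan region $Y_U$ and a homeomorphism $\theta_U\colon\partial Y_U\to\Ci$ such that
\[
\delta(\theta_U(s),\theta_U(t))\leq|s-t|\leq C\delta(\theta_U(s),\theta_U(t)).
\]
We extend $\theta_U$ to $Y_U$ by the Schoenflies theorem. Properties (i)--(iii) follow.

For (iv), take points of the given set at mutual distances at least $Cr$, with $C$ as in (ii). If there are at least two of them, then the arcs between consecutive points give non-overlapping walks of size at least $r$ whose traces meet $B(x,r)$. So there are at most $N$ such points, and a maximal choice gives the cover.
\end{proof}

\section{Proof of Proposition \ref{packing}}\label{packingproof}

We begin with a topological fact in the spirit of Moore's triod theorem. A related count, for quasitripods in the Euclidean plane, appears in \cite{ER}.

\begin{lemma}\label{k33}
Let $B_1,B_2,B_3\subset X$ be pairwise disjoint balls. There are no three pairwise non-overlapping walks whose traces all meet each of these balls.
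\end{lemma}

\begin{proof}
Suppose that $(U_k,I_k)$, $k=1,2,3$, are such walks. Choose $s_{k,j}\in I_k$ with $x_{k,j}:=\varphi_{U_k}(s_{k,j})\in B_j$. Join an interior point of the convex hull of $I_k$ to $s_{k,1},s_{k,2},s_{k,3}$ by segments, and apply $\varphi_{U_k}$. This gives a tripod with center $u_k\in U_k$, which meets $X$ only at its endpoints $x_{k,j}$. The convex hulls of arcs with disjoint interiors have disjoint interiors, so the three tripods are pairwise disjoint outside $X$.

Since $B_j$ is arcwise connected, it contains a point $v_j$ and three possibly degenerate arcs from $v_j$ to $x_{1,j},x_{2,j},x_{3,j}$, any two of which meet only at $v_j$. Together with the tripods, these arcs form a copy of $K_{3,3}$ in $\Sp$ with vertices $u_k$ and $v_j$. This is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{packing}]
Cover $B(x,2r)$ by $M=M(L)$ balls of radius $r/20$. The trace of a walk in the family is connected, has diameter at least $r$, and contains a point $y\in B(x,r)$. It therefore contains points at distances $0$, $r/4$ and $r/2$ from $y$. They lie in $B(x,2r)$ and are at least $r/4$ apart, so they belong to three pairwise disjoint balls of the cover. By Lemma \ref{k33}, each triple of balls arises from at most two walks. The claim holds with $N=2M^3$.
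\end{proof}

\section{Filling the faces}\label{filling}

Let $X$ be admissible, with connected balls. We glue each $Y_U$ to $X$ along $\psi_U|_{\partial Y_U}$, and identify the interior of $Y_U$ with $U$ by $\psi_U$. As a set, the result is $\Sp$.

A \emph{step} is either a pair $x,y\in X$, with length $d(x,y)$, or a pair $\psi_U(s),\psi_U(t)$ with $s,t\in Y_U$, with length $|s-t|$. Let $D(z,w)$ be the infimum of the total lengths of finite chains of steps from $z$ to $w$.

Two consecutive steps which meet inside a face can be merged. By Lemma \ref{disk}(i), a step with $s,t\in\partial Y_U$ can be replaced by a step in $X$. So it suffices to use single steps, and chains which consist of a step in $X$ with at most one step before it and one after it. Consequently:
\begin{itemize}
\item $D$ is a metric, and $D=d$ on $X$;
\item $\psi_U$ is $1$-Lipschitz on $Y_U$, and a local isometry in its interior;
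\item for every $s\in Y_U$,
\begin{equation}\label{depth}
\dist_D(\psi_U(s),X)=\dist(s,\partial Y_U).
\end{equation}
\end{itemize}
We write $Z:=(\Sp,D)$ and denote its balls by $B_Z$.

The metric $D$ induces the usual topology. By compactness it is enough to check that $z_n\to z$ in $\Sp$ implies $D(z_n,z)\to0$, and we may pass to subsequences. The claim is clear if all $z_n$ lie in $X$. If they lie in one face $U$, their preimages subconverge in $Y_U$ to a preimage of $z$, and $\psi_U$ is $1$-Lipschitz. If they lie in distinct faces $U_n$, then $z\in X$, and a shortest spherical arc from $z_n$ to $z$ contains a point $x_n\in\partial U_n$. Now $d(x_n,z)\to0$, while $D(z_n,x_n)\leq C\diam(\partial U_n)\to0$ by (A3).

The first part of Theorem \ref{main} is a consequence of Theorem \ref{BKthm} and the following result.

\begin{theorem}\label{sphere}
The space $Z$ is Ahlfors $2$-regular and LLC, with constants depending only on $L$ and $Q$.
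\end{theorem}

\section{Proof of Theorem \ref{sphere}}\label{sphereproof}

The maps $\psi_U$ can identify distant points, but they cannot shrink connected sets by much.

\begin{lemma}\label{lift}
Let $U$ be a face, $x\in X$ and $r>0$. The set $\psi_U^{-1}(B_Z(x,r))$ can be covered by $N$ disks of radius $Cr$, and it is empty unless $\partial U$ meets $B(x,r)$. Moreover, every connected set $E\subset Y_U$ satisfies
\begin{equation}\label{conn}
\diam(E)\leq C\diam_D(\psi_U(E)).
\end{equation}
\end{lemma}

\begin{proof}
Every point of $\psi_U^{-1}(B_Z(x,r))$ is within distance $r$ of the set in Lemma \ref{disk}(iv). This gives the first claim.

Let $r>\diam_D(\psi_U(E))$. If $\dist_D(\psi_U(E),X)\geq r$, then $\psi_U$ is isometric on $E$. Otherwise $\psi_U(E)\subset B_Z(x,2r)$ for some $x\in X$. Then the connected set $E$ is covered by $N$ disks of radius $Cr$, and \eqref{conn} follows.
\end{proof}

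The proof of the theorem has three steps. Diameters in $Z$ refer to $D$.

\textbf{Step 1: Upper regularity.}
Let $x\in X$ and $r>0$. As in \cite{LR}, we treat large and small holes separately. By Lemma \ref{lift} and \eqref{large}, at most $N$ faces with $\diam(\partial U)\geq r$ meet $B_Z(x,r)$, and each contributes area at most $Cr^2$. Any other face which meets this ball has $\partial U\subset B(x,2r)$ and area at most $C\diam(\partial U)^2$. Thus (A3) gives
\[
\Ha^2(B_Z(x,r))\leq Cr^2+\Ha^2(B(x,r))+C\sum_{\partial U\subset B(x,2r)}\diam(\partial U)^2\leq Cr^2 .
\]
A general ball $B_Z(z,r)$ either lies in some $B_Z(x,2r)$ with $x\in X$, or is the image of a Euclidean disk of radius $r$ under some $\psi_U$. The upper bound follows in both cases.

\textbf{Step 2: Linear local connectivity.}
Each $Y_U$ is of $C$-bounded turning: join two points by a segment, and replace the part between its first and last points on $\partial Y_U$ by the arc in Lemma \ref{disk}(iii). Since $X$ is of bounded turning as well, so is $Z$. This is the first LLC condition.

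For the second, it suffices to prove that
\begin{equation}\label{jordan}
\begin{gathered}
\text{every Jordan curve }\gamma\subset Z\text{ has a complementary}\\
\text{component of diameter at most }C\diam(\gamma).
\end{gathered}
\end{equation}
Indeed, if the closed ball of radius $r$ about $z$ separates two points, then so does a Jordan curve in $B_Z(z,2r)$. By \eqref{jordan}, one of the two points then lies in $B_Z(z,Cr)$.

If $\gamma$ lies in a face $U$, then $\psi_U^{-1}(\gamma)$ bounds a region in $Y_U$, and \eqref{jordan} follows from \eqref{conn}. So assume that $\gamma$ contains a point $x\in X$, and put $r:=\diam(\gamma)$.

The components $\beta_n$ of $\gamma\setminus X$ are open arcs in faces $U_n$. Applying \eqref{conn} to the ends of $\beta_n$, we see that its lift to $Y_{U_n}$ has limits $s_n,t_n\in\partial Y_{U_n}$ at both ends. Let $I_n$ be the arc joining them in Lemma \ref{disk}(iii), or a point if $s_n=t_n$. The lift and $I_n$ bound a closed Jordan region in $Y_{U_n}$ of diameter at most $C\diam(\beta_n)$. Hence $\beta_n$ is homotopic, with fixed endpoints, to a path in $X$, through a set of diameter at most $C\diam(\beta_n)$. If there are infinitely many arcs $\beta_n$, their diameters tend to zero. The homotopies therefore combine to a homotopy in $B_Z(x,Cr)$ from $\gamma$ to a loop $\gamma'$ in $X$.

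Suppose that $\gamma$ separates two points $a,b\notin B_Z(x,\lambda r)$, where $\lambda$ is large. Then $\gamma'$ is not contractible in $Z\setminus\{a,b\}$, so its image separates $a$ and $b$. This image is a locally connected continuum, and hence contains a Jordan curve $J$ separating $a$ and $b$; see \cite[Chapter VI]{Why}. Let $V$ be the component of $\Sp\setminus J$ given by (A2), so that $\diam(X\cap\overline V)\leq Cr$. A face which meets $V$ is contained in $V$, and its boundary lies in $X\cap\overline V$. By Lemma \ref{disk}(ii), its diameter is at most $Cr$. Thus $V\subset B_Z(x,Cr)$. Since $V$ contains $a$ or $b$, this is a contradiction when $\lambda$ is large enough, and \eqref{jordan} follows.

\textbf{Step 3: Lower regularity.}
Let $z\in Z$ and $0<r\leq\diam(Z)$, and choose $w$ with $D(z,w)\geq r/2$. For $r/8<t<r/4$, the compact set $S(z,t)$ separates $z$ from $w$, and so does one of its components. Both points are at distance at least $r/8$ from that component, so its diameter is at least $cr$ by Step 2. The coarea inequality for $D(z,\cdot)$ yields
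\[
cr^2\leq\int_{r/8}^{r/4}\Ha^1(S(z,t))\,dt\leq\frac4\pi\,\Ha^2(B_Z(z,r)).
\]
This proves Theorem \ref{sphere}, and with it the first part of Theorem \ref{main}. \qed

\section{Necessity, and proof of Theorem \ref{porous}}\label{porousproof}

\begin{proof}[Proof of the converse in Theorem \ref{main}]
Let $X\subset\Sp$ be of bounded turning for the spherical metric. In this proof, balls are spherical disks. Conditions (A1) and (A2) are clear.

Fix a face $U$ and let $K:=\Sp\setminus U$. Any two points of $K$ are joined by a path in $K$ whose diameter is at most $C$ times their distance. To see this, take a shortest spherical arc, and replace the part between its first and last points on $\partial U$ by a path in $X$.

Let $x\in\partial U$ and $0<r\leq\diam(\partial U)/3$. We claim that
\begin{equation}\label{fat}
U\cap B(x,r)\text{ contains a ball of radius }cr .
\end{equation}
Suppose that every point of the circle $S(x,r/2)$ is within distance $\epsilon r$ of $K$. Choose points along the circle with gaps at most $\epsilon r$, move them to nearest points of $K$, and join consecutive ones in $K$ by paths of diameter at most $C\epsilon r$. For small $\epsilon$, the resulting loop is homotopic to the circle in $B(x,r)\setminus B(x,r/4)$. It then separates $B(x,r/4)$ from $\Sp\setminus B(x,r)$. But $U$ is connected and meets both sets. This proves \eqref{fat}.

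By \eqref{fat}, the sets $\partial U$ are uniformly porous, which gives (A4). Moreover, if $\partial U\subset B(x,r)$, then $U\cap B(x,2r)$ has area at least $c\diam(\partial U)^2$. The faces are disjoint, so summing gives (A3).
\end{proof}

\begin{lemma}\label{low}
A planar continuum $X$ which satisfies {\rm(A1)} and {\rm(A2)} and has Assouad dimension less than $2$ is admissible. Moreover, it is porous in the sphere $Z$ of Section \ref{filling}.
\end{lemma}

\begin{proof}
Let $X$ be $(L,Q)$-homogeneous with $Q<2$. Then (A4) holds and $\Ha^2(X)=0$. For $t\leq2r$, the ball $B(x,r)$ is covered by $C(r/t)^Q$ balls of radius $t$. By \eqref{large}, at most $C(r/t)^Q$ faces satisfy $\partial U\subset B(x,r)$ and $t\leq\diam(\partial U)<2t$. Summing over $t=2^{1-k}r$ gives
\[
\sum_{\partial U\subset B(x,r)}\diam(\partial U)^2\leq Cr^2\sum_{k=0}^\infty2^{-k(2-Q)}\leq Cr^2 ,
\]
which is (A3).

Next, let $r\leq\diam(Z)$, and suppose that every point of $B_Z(z,r/2)$ is within distance $\epsilon r$ of $X$, where $\epsilon<1/2$. Then this ball is covered by $C\epsilon^{-Q}$ balls of radius $2\epsilon r$. Theorem \ref{sphere} gives $1\leq C\epsilon^{2-Q}$. So $\epsilon$ is bounded from below, and $X$ is porous.
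\end{proof}

\begin{proof}[Proof of Theorem \ref{porous}]
The conditions are quasisymmetrically invariant and hold for porous continua in $\Sp$, so they are necessary. If they hold, we may assume after a quasisymmetric change of metric that Lemma \ref{low} applies. Then the quasisymmetric map $F\colon Z\to\Sp$ takes the porous set $X$ to a porous set.
\end{proof}

\section{Proof of Theorem \ref{tree}}

Every tree embeds topologically into the plane. Theorems \ref{Kthm} and \ref{porous} therefore already show that every quasiconformal tree $T$ embeds quasisymmetrically. To make the image quasiconvex, we place $T$ in a larger tree with many mirror symmetries, and embed that tree so that the symmetries become anticonformal. Constants may depend on $T$ until the end of Step 5.

\textbf{Step 1: Branches.}
Attach the midpoint of a segment $\alpha_0$ of length $\diam(T)$ to a non-cut point of $T$, adding distances across this point. The result is a quasiconformal tree $S$. By \eqref{normal}, we may assume that $d(x,y)=\diam[x,y]$ on $S$.

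We define \emph{branches} $v$, each consisting of a subtree $S_v$, a non-cut point $b_v$ of $S_v$, and an arc $\alpha_v\subset S_v$ starting at $b_v$. The root branch consists of $S_0=S$, an endpoint $b_0$ of $\alpha_0$, and $\alpha_0$. The \emph{children} $w$ of a branch $v$ are obtained as follows: $S_w$ is the closure of a component of $S_v\setminus\alpha_v$, the point $b_w$ is its unique point on $\alpha_v$, and $\alpha_w$ joins $b_w$ to a point of $S_w$ farthest from $b_w$. Then $b_w\neq b_v$, and $\diam(\alpha_v)\geq\diam(S_v)/2$ for all $v$. The root has one child, and $S_1=T$.

If $\diam(\alpha_v)\geq r$, choose $y_v\in\alpha_v$ at distance $r$ from $b_v$. Given two such branches $v\neq w$, we may assume that $v$ is not an ancestor of $w$. Then $[y_v,y_w]$ contains $b_v$, so $d(y_v,y_w)\geq r$. By doubling,
\begin{equation}\label{count}
\#\{v:\ \diam(\alpha_v)\geq r,\ d(x,b_v)\leq10r\}\leq C
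\end{equation}
for all $x\in S$ and $r>0$. In particular, only finitely many $S_v$ have diameter above a given positive number. Also, $\diam(S_v)$ is halved after a bounded number of generations. So there is a $0<\kappa<1$ such that
\begin{equation}\label{decay}
\diam(S_w)\leq C\kappa^n\diam(S_v)
\end{equation}
when $w$ is $n$ generations below $v$. Each point of $S$ lies on some $\alpha_v$, or is the common point of an infinite nested sequence of subtrees $S_v$.

\textbf{Step 2: A symmetric tree.}
The \emph{spine} of a closed isosceles triangle is the segment from its apex halfway to the midpoint of its base. To each branch $v$ we assign such a triangle $\Delta_v\subset\C$, and a homeomorphism $p$ from its spine onto $\alpha_v$ which takes the apex to $b_v$.

The triangle $\Delta_0$ is arbitrary. Given $\Delta_v$, enumerate the children of $v$. For the $k$th child $w$, choose $\Delta_w$ with apex at $p^{-1}(b_w)$ and with $\diam(\Delta_w)\leq2^{-k}\diam(\Delta_v)$. We require that, apart from its apex, $\Delta_w$ lies in the interior of $\Delta_v$, strictly to the left of its axis, and misses the triangles of the earlier children.

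Let $\iota_v$ be the reflection in the axis of $\Delta_v$. If $v$ has ancestors $v_0,\dots,v_{n-1}$, listed from the root, then the \emph{cells} over $v$ are the triangles
\begin{equation}\label{cells}
\iota_{v_0}^{e_1}\circ\dots\circ\iota_{v_{n-1}}^{e_n}(\Delta_v),\qquad e_1,\dots,e_n\in\{0,1\}.
\end{equation}
We transport $p$ to their spines by the same isometries. Let $X\subset\C$ be the closure of the union of the spines of all cells.

Only finitely many cells have diameter above a given positive number. It follows that $X$ is a tree, consisting of the spines and the common points of infinite nested sequences of cells. Each cell $\Delta$ has only its apex in $X\cap\partial\Delta$. By Step 1, $p$ extends to a continuous map $X\to S$. It is injective on each arc starting from the apex $x_0$ of $\Delta_0$. We set
\[
d_X(x,y):=\diam p([x,y]).
\]
This metric induces the topology of $X$, and $d_X(x,y)$ is the diameter of $[x,y]$. The spines of the triangles $\Delta_v$, $v\neq0$, span an isometric copy of $T$ in $X\cap\Delta_1$. For a cell $\Delta$, let $\iota_\Delta\colon X\to X$ be the reflection in its axis on $X\cap\Delta$, and the identity elsewhere. Since $p\circ\iota_\Delta=p$, this map is an isometry.

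\begin{lemma}\label{pieces}
The space $(X,d_X)$ is a quasiconformal tree. Every arc in $X$ of diameter $r$ is, up to its endpoints, the union of at most two finite or infinite sequences $(\gamma_n)_{n\geq0}$ of subarcs of spines, with $\diam(\gamma_n)\leq C\kappa^nr$. One of these subarcs has diameter at least $cr$.
\end{lemma}

\begin{proof}
To prove doubling, we bound the cardinality of a finite set $A\subset X$ with mutual distances in $[r,4r]$. Since $S$ is doubling and $p$ is $1$-Lipschitz, we may assume that $\diam p(A)<r/4$. Let $o$ be the last common point of the arcs $[b_0,p(x)]$, $x\in A$. For each $x\in A$ there is a $y\in A$ with $o\in[p(x),p(y)]$. Hence the point $x^*\in[x_0,x]$ with $p(x^*)=o$ satisfies $d_X(x,x^*)<r/4$.

The points $x^*$ thus lie in $p^{-1}(o)$ and have mutual distances in $[r/2,5r]$. Let $v_0,v_1,\dots$ be the branches along which $[b_0,o]$ runs. A point of $p^{-1}(o)$ is determined by the exponents $e_j$ in \eqref{cells}. If two such points first differ at the index $j$, then their distance is $d(o,b_{v_j})\leq\diam(\alpha_{v_j})$. By \eqref{count}, at most $C$ indices $j$ give a distance in $[r/2,5r]$. So $\#A\leq2^C$.

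Next, split a given arc at the point where it is first reached from $x_0$. Each part runs along the spines of a nested sequence of cells, which gives the subarcs $\gamma_n$. For $n\geq1$, the apex of the $n$th cell lies on the arc. By \eqref{count}, at most $C$ of the corresponding subtrees $S_v$ have diameter at least $r$. From then on \eqref{decay} applies, and so $\diam(\gamma_n)\leq C\kappa^nr$. The diameters of all the subarcs add up to at least $r$, so the last claim follows.
\end{proof}

\textbf{Step 3: A symmetric measure on the circle.}
The tree $X$ has a single face $U$. Write $\varphi:=\varphi_U$ and $\pi:=\varphi|_{\Ci}$. By Proposition \ref{packing}, applied with small $r$, each fiber of $\pi$ has at most $N$ points.

Let $\Delta\neq\Delta_0$ be a cell with apex $b$. Then $(X\cap\Delta)\setminus\{b\}$ is one of at least two components of $X\setminus\{b\}$. By \cite[Proposition 2.5]{Pom}, its preimage under $\pi$ is an open arc $I_\Delta$, whose two distinct endpoints are mapped to $b$. The preimage of $\operatorname{int}(\Delta)\setminus X$ under $\varphi$ is a Jordan domain, bounded by $I_\Delta$ and a crosscut. The reflection of $\Delta$ induces an anticonformal involution of this domain, which extends to its closure by Carath\'eodory's theorem. We obtain an orientation-reversing homeomorphism $\sigma_\Delta$ of $I_\Delta$ with
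\begin{equation}\label{equiv}
\pi\circ\sigma_\Delta=\iota_\Delta\circ\pi .
\end{equation}

The compact doubling space $X$ carries a doubling measure \cite[Theorem 13.3]{Hei}. Averaging over the compact isometry group of $X$, we get a doubling measure $\nu$ which is invariant under every $\iota_\Delta$. Since $X$ is connected, there is an $a>0$ such that
\begin{equation}\label{reverse}
\nu(B(x,r))\leq C(r/R)^a\,\nu(B(x,R)),\qquad 0<r\leq R\leq\diam(X);
\end{equation}
see \cite[Chapter 13]{Hei}. For Borel sets $E\subset\Ci$ we define
\[
\mu(E):=\int_X\#\big(E\cap\pi^{-1}(x)\big)\,d\nu(x).
\]
This is a finite measure without atoms. By \eqref{equiv}, $\sigma_\Delta$ preserves $\mu$ on $I_\Delta$.

\begin{lemma}\label{measure}
If $I\subset\Ci$ is a closed arc of size $r$ and $x\in\pi(I)$, then
\[
c\,\nu(B(x,r))\leq\mu(I)\leq C\,\nu(B(x,r)).
\]
\end{lemma}

\begin{proof}
We have $\nu(\pi(I))\leq\mu(I)\leq N\nu(\pi(I))$, which gives the upper bound. By Lemma \ref{pieces}, $\pi(I)$ contains a subarc $[x_1,x_2]$ of the spine of some cell $\Delta$, with $d_X(x_1,x_2)\geq cr$. Let $G$ be the component of $X\setminus\{x_1,x_2\}$ which contains the interior of this subarc. Some point of the subarc is at distance at least $cr/2$ from both endpoints, and $G$ contains the ball of radius $cr/2$ about it. As $\nu$ is doubling and invariant, it suffices to show that
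\[
G\subset\pi(I)\cup\iota_\Delta(\pi(I)).
\]

Suppose that $y\in G$ and that neither $y$ nor $y':=\iota_\Delta(y)$ lies in $\pi(I)$. Then $y$ and $y'$ lie in mirror cells attached at an interior point $m$ of $[x_1,x_2]$. Choose preimages $s_1,s_2\in I$ of $x_1,x_2$, and preimages $t,t'\notin I$ of $y,y'$. The chords of $\D$ from $s_1$ to $s_2$ and from $t$ to $t'$ are disjoint. Their images under $\varphi$, together with $[x_1,x_2]$ and $[y,y']$ respectively, are Jordan curves which meet only at $m$. At $m$ the second curve passes from one side of the first to the other. This contradicts the Jordan curve theorem.
\end{proof}

\textbf{Step 4: Anticonformal reflections.}
By Theorem \ref{Kthm}, $X$ has a metric $d'$ of Assouad dimension less than $2$ which is quasisymmetrically equivalent to $d_X$. By Lemma \ref{low}, $(X,d')$ is admissible. Let $Y$, $\theta$, $\psi=\varphi\circ\theta$ and $Z$ be the objects of Sections \ref{walks} and \ref{filling} for this metric, and let $F\colon Z\to\Sp$ be quasisymmetric.

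Choose a homeomorphism $h$ of $\Ci$ which takes arc length to a multiple of $\mu$. We claim that $g:=\theta^{-1}\circ h\colon\Ci\to\partial Y$ is quasisymmetric. Let $I,I'$ be arcs with a common point and with $\mu(I)\leq\mu(I')$. By Lemma \ref{measure} and \eqref{reverse}, the $d_X$-size of $I$ is at most $C$ times that of $I'$. By \eqref{qsdiam} the same holds for $d'$. Lemma \ref{disk}(i)--(ii) then gives
\[
\diam\theta^{-1}(I)\leq C\diam\theta^{-1}(I').
\]
If $|s-t|\leq|s-u|$, then the shorter arc from $s$ to $t$ is no longer than either arc from $s$ to $u$. With Lemma \ref{disk}(iii) we obtain $|g(s)-g(t)|\leq C|g(s)-g(u)|$, which proves the claim.

By the classical extension theorems for quasicircles \cite[Chapter 5]{Pom}, $g$ extends to a quasisymmetric homeomorphism $H\colon\overline\D\to Y$. Put
\[
\Phi:=F\circ\psi\circ H\colon\overline\D\to\Sp .
\]
Since $\psi$ is a local isometry in the interior of $Y$, the map $\Phi$ is quasiconformal in $\D$, possibly sense-reversing. By the measurable Riemann mapping theorem, we may postcompose $F$ with a quasisymmetric map of $\Sp$ so that $\Phi$ is conformal in $\D$.

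From now on we consider cells $\Delta\subset\Delta_1$. Let $J_\Delta:=h^{-1}(I_\Delta)$, and let $W_\Delta\subset\D$ be the region between $J_\Delta$ and the hyperbolic geodesic $\ell_\Delta$ with the same endpoints. Then $W_\Delta\subset W_{\Delta_1}$. We identify $\Sp$ with $\C\cup\{\infty\}$ so that $\infty$ is the image of a point of $\D\setminus\overline{W}_{\Delta_1}$. All the images below then lie in a fixed compact subset of $\C$, on which we use the Euclidean metric.

Fix such a cell $\Delta$, with apex $b$. The set $W_\Delta\cup J_\Delta$ is open in $\overline\D$ and is a union of fibers of $\Phi$. So
\[
V:=\Phi(W_\Delta\cup J_\Delta)
\]
is open. It is a Jordan domain with boundary $\Phi(\ell_\Delta)\cup\{F(b)\}$.

The map $h^{-1}\circ\sigma_\Delta\circ h$ of $J_\Delta$ preserves length and reverses orientation. It is therefore the restriction of the reflection $\sigma$ in a diameter of $\D$, and $\sigma$ preserves $W_\Delta$. By \eqref{equiv}, the formula $R\circ\Phi=\Phi\circ\sigma$ defines a continuous involution $R$ of $V$, which fixes the image of the spine of $\Delta$ pointwise.

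Outside $F(X)$, the map $R$ is anticonformal, injective and bounded, so $R\in W^{1,2}(V\setminus F(X))$. The tree $F(X)$ is of bounded turning. By Theorem \ref{john} and Weyl's lemma, $R$ is anticonformal in all of $V$. The fixed set of an anticonformal involution of a Jordan domain is a hyperbolic geodesic. Hence
\begin{equation}\label{geod}
\begin{gathered}
F\text{ maps the spine of }\Delta\text{, without its apex,}\\
\text{into a hyperbolic geodesic of }V .
\end{gathered}
\end{equation}

\textbf{Step 5: Quasiconvexity.}
We first show that
\begin{equation}\label{cigar}
\dist(z,\partial V)\geq c\,|z-F(b)|\qquad\text{for all }z\in F(X).
\end{equation}
If $\zeta\in\ell_\Delta$ and $\xi$ is the nearer endpoint of $\ell_\Delta$, then $|\zeta-\xi|\leq C(1-|\zeta|)$. The quasisymmetry of $H$ and \eqref{depth} give
\[
D(\psi(H(\zeta)),b)\leq|H(\zeta)-H(\xi)|\leq C\dist_D(\psi(H(\zeta)),X).
\]
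Since $F$ is quasisymmetric, $|\Phi(\zeta)-F(b)|\leq C|\Phi(\zeta)-z|$ for all $z\in F(X)$. Now \eqref{cigar} follows from the triangle inequality.

Let $\gamma$ be the image under $F$ of a subarc of the spine of $\Delta$ which avoids $b$, and let $r:=\diam(\gamma)$. We claim that its endpoints can be joined in $V$ by a path of length at most $Cr$. If $\dist(\gamma,F(b))>r/c$, with $c$ as in \eqref{cigar}, we use the segment between them. Otherwise $\gamma$ lies within distance $Cr$ of $F(b)$. Cover $\gamma$ by disks with centers $z\in\gamma$ and radii $c|z-F(b)|$, using a bounded number of centers in each dyadic annulus about $F(b)$. These disks lie in $V$, their union is connected, and their radii add up to at most $Cr$. So their union contains the required path.

By \eqref{geod} and the Gehring--Hayman theorem,
\begin{equation}\label{length}
\operatorname{length}(\gamma)\leq C\diam(\gamma),
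\end{equation}
with $C$ independent of $\Delta$. By taking limits, \eqref{length} also holds for subarcs which end at $b$.

Finally, let $x,y$ be points of the copy of $T$ in $X\cap\Delta_1$, and decompose $[x,y]$ as in Lemma \ref{pieces}. The map $F$ is quasisymmetric on the connected space $(X,d_X)$. So \eqref{qsdiam} gives an $a>0$ such that
\[
\diam F(\gamma_n)\leq C\kappa^{an}\diam F([x,y])\leq C\kappa^{an}|F(x)-F(y)| .
\]
Summing \eqref{length} over the subarcs, we find that $F([x,y])$ has length at most $C|F(x)-F(y)|$. Thus $f:=F|_T$ is a quasisymmetric embedding with quasiconvex image. The complement of the image is a John domain by Theorem \ref{john}.

It remains to see that the constants are uniform. If they are not, there are trees $T_n$ with common doubling and bounded turning constants, such that $T_n$ has no $\eta_n$-quasisymmetric embedding with $n$-quasiconvex image, where $\eta_n(t):=n\max\{t^n,t^{1/n}\}$. Scale $T_n$ to have diameter $2^{-n}$, and attach it at one point to $2^{-n}\in[0,1]$. The union of $[0,1]$ and all the $T_n$ is a quasiconformal tree. Restricting its embedding to $T_n$, for large $n$, gives a contradiction. The John constant is then uniform by Theorem \ref{john}. \qed

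\end{document}
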